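\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=29mm]{geometry}
\makeatletter
\renewcommand\subsection{\@startsection{subsection}{2}{\z@}%
 {1.6ex \@plus .6ex}{-1em}{\normalfont\normalsize\bfseries}}
\makeatother

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\VV}{\mathcal V}
\newcommand{\II}{\mathrm{II}}
\newcommand{\detp}{\det\nolimits_+}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}

\title{The total curvature inequality in Cartan--Hadamard manifolds of dimension at most six}
\author{Claude}
\date{Autonomous unpublished manuscript}

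\begin{document}
\maketitle

\begin{abstract}
We prove that a closed convex hypersurface in a Cartan--Hadamard manifold of dimension at most six has at least the total Gauss--Kronecker curvature of a Euclidean sphere. This settles a problem of Willmore--Saleemi and Gromov in dimensions four, five and six. In the same manifolds we obtain the Chern--Lashof inequality in every codimension, and the sharp isoperimetric inequality for all minimal submanifolds of codimension at most two.
\end{abstract}

\section{Introduction}

\subsection{Results}
A Cartan--Hadamard manifold is a complete, simply connected Riemannian manifold of nonpositive sectional curvature. We write $\omega_n$ and $s_{n-1}$ for the volumes of the unit ball and the unit sphere of $\R^n$. For a symmetric bilinear form $A$, put $\detp A=\det A$ if $A\geq0$, and $\detp A=0$ otherwise. For a submanifold $\Sigma$, let $\II$ be the second fundamental form, $H=\tr\II$ the mean curvature vector, $\nu\Sigma$ the normal bundle and $\nu^1\Sigma$ the unit normal bundle.

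\begin{theorem}\label{thm:main}
Let $M$ be a Cartan--Hadamard manifold of dimension $n\leq6$. Every closed immersed $C^{1,1}$ submanifold $\Sigma$ of $M$ satisfies
\begin{equation}\label{eq:CL}
 \int_{\nu^1\Sigma}\detp\langle\II,\xi\rangle\,d\xi\geq s_{n-1}.
\end{equation}
In particular, the Gauss--Kronecker curvature $GK$ of every closed convex $C^{1,1}$ hypersurface $\Gamma\subset M$ satisfies
\begin{equation}\label{eq:main}
 \int_\Gamma GK\geq s_{n-1}.
\end{equation}
\end{theorem}

Small geodesic spheres show that the constant is optimal in every $M$. Using the normals $\xi$ and $-\xi$, we get from \eqref{eq:CL} the Chern--Lashof inequality $\int_{\nu^1\Sigma}|\det\langle\II,\xi\rangle|\geq2s_{n-1}$ for $\dim\Sigma\geq1$.

The sharp filling inequality \cite{OAI2,Lytchak} bounds the volume of a minimal submanifold if it minimizes volume. Our second result needs no minimizing property.

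\begin{theorem}\label{thm:MS}
Let $M$ be a Cartan--Hadamard manifold of dimension $n\leq6$. Let $\Sigma$ be a smooth compact immersed submanifold, possibly with boundary, of dimension $m\geq2$ and codimension at most two. Then every smooth function $h>0$ on $\Sigma$ satisfies
\begin{equation}\label{eq:MS}
 \int_\Sigma\sqrt{|\nabla h|^2+h^2|H|^2}+\int_{\partial\Sigma}h
 \geq m\,\omega_m^{1/m}\Bigl(\int_\Sigma h^{\frac m{m-1}}\Bigr)^{\frac{m-1}m}.
\end{equation}
In particular, $|\partial\Sigma|^m\geq m^m\omega_m|\Sigma|^{m-1}$ whenever $\Sigma$ is minimal.
\end{theorem}

We make no claim for $n\geq7$, and we do not discuss the equality cases.

\subsection{History}
For $n\leq3$, inequality \eqref{eq:main} follows from the Gauss--Bonnet theorem. In higher dimensions the question goes back to Willmore and Saleemi \cite{WS} in 1966. It was posed by Gromov \cite[p.~66]{BGS} and is Problem~1.1 of Ghomi and Spruck \cite{GS}. The closest earlier results for $n\geq4$ restrict the ambient curvature:
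\begin{itemize}
\item \eqref{eq:main} holds if the curvature is constant near $\Gamma$, by Ghomi--Stavroulakis \cite{GSt};
\item it holds if $M$ has nullity at least $n-3$, and under certain pinching conditions, by Ghomi \cite{Gh1,Gh2}, who uses the Chern--Gauss--Bonnet theorem, as we do;
\item a lower bound depending on the diameter holds in symmetric spaces, by Li--Lin--Xu \cite{LLX}.
\end{itemize}

The problem owes its prominence to isoperimetry. The Euclidean total curvature bound drives Almgren's proof of the optimal filling inequality \cite{Almgren}, and \eqref{eq:main} implies the Cartan--Hadamard conjecture \cite{Kleiner,GS}. That conjecture was recently proved by Chen--Ghomi--Wang \cite{CGW} for $n\leq9$ and by OpenAI \cite{OAI1} in general; see also \cite{ADNR}. For fillings in CAT(0) spaces see \cite{OAI2,Lytchak}. These proofs bypass \eqref{eq:main}: they control the trace of the second fundamental form rather than its determinant.

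For $M=\R^n$, Theorem~\ref{thm:MS} is due to Brendle \cite{Brendle}. In Cartan--Hadamard manifolds, Hoffman and Spruck \cite{HS} proved \eqref{eq:MS} with a non-sharp constant. Sharp $L^2$ and logarithmic Sobolev inequalities for submanifolds appear in \cite{OAI1,ChenMa}.

\subsection{Main steps}
Both theorems follow from a sharp estimate of Alexandrov--Bakelman--Pucci type. Codimension zero is allowed in it.

\begin{proposition}\label{prop:ABP}
Let $M$ be a Cartan--Hadamard manifold of dimension $4\leq n\leq6$. Let $\Sigma$ be a compact immersed $C^{1,1}$ submanifold, and let $u\in C^{1,1}(\Sigma)$ have outer conormal derivative at least $1$ along the possibly empty boundary. Then, for every Borel function $f\geq0$ on $[0,\infty)$ vanishing on $[1,\infty)$,
\begin{equation}\label{eq:ABP}
 \int_\Sigma\int_{\nu_x\Sigma}f(|\nabla u+y|)\,
 \detp\bigl(\nabla^2u-\langle\II,y\rangle\bigr)\,dy\,dx
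 \geq\int_{\R^n}f(|\xi|)\,d\xi.
\end{equation}
\end{proposition}

In $\R^n$ one proves this with the convex envelope $v$ of $u$. Its gradient has degree one, and its Monge--Amp\`ere measure $\mu_0$ lives on the contact set $\{v=u\}$. In $M$, the degree formula is replaced by the Chern--Gauss--Bonnet formula, recalled in Sections~\ref{sec:prelim} and~\ref{sec:setting}. It contains further measures $\mu_1,\mu_2,\mu_3$, of degree one, two and three in the curvature. The sign of $\mu_1$ is favourable and that of $\mu_2$ is not.

We therefore take the envelope in a smaller class of convex functions, cut out by two conditions. The first requires the gradient to have length almost $1$ or more. This makes $\mu_3$ negligible and confines the problem to the points where $v$ is singular. The second imposes extra convexity, measured by a weight $\ell$. By an algebraic estimate in Section~\ref{sec:algebra}, it yields a gain $\mu_1\geq\sqrt2\,\ell^2\mu_2$. The price is a Monge--Amp\`ere mass $\ell^4\mu_2$ away from the contact set.

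To balance gain and price, we concentrate the Thom form near the unit sphere bundle. The price is then paid only on the unit sphere, while the gain is collected on the whole unit ball. In Section~\ref{sec:contraction} we show that along each subdifferential $\mu_2$ contracts like a measure of dimension $n-4$. For $n\leq6$ this produces a good weight for any given $v$ (Section~\ref{sec:weight}). Since the envelope depends on the weight in turn, we need a fixed point (Section~\ref{sec:fixed}). Sections~\ref{sec:envelope} and~\ref{sec:end} finish the proof.

Some of these ideas have models elsewhere. The use of an envelope in a smaller cone imitates the plurisubharmonic envelopes of Bedford--Taylor \cite{BT}. Convexity of the weight in the gradient variable plays the role of the Ma--Trudinger--Wang condition \cite{MTW}. The approximation by finitely many centers in Section~\ref{sec:contraction} is borrowed from work such as \cite{CD}, and the partition of unity in Section~\ref{sec:fixed} from Ky Fan's minimax inequality. Theorem~\ref{thm:MS} follows from \eqref{eq:ABP} by Brendle's argument.

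\section{Notation and preliminaries}\label{sec:prelim}
Throughout, $M$ is an oriented Cartan--Hadamard manifold, $d_o$ is the distance to $o\in M$, and $\log_x=\exp_x^{-1}$. We identify vectors with covectors, and symmetric forms with self-adjoint operators. The Levi-Civita connection splits $T_{(x,\xi)}TM$ into a horizontal and a vertical copy of $T_xM$.

\subsection{Curvature forms}
Take a local oriented orthonormal frame $(e_i)$. Let $\Omega^{ij}$ be the curvature forms, with $\Omega^{ij}(e_i,e_j)$ the sectional curvature, and let $D\xi^i$ be the vertical coordinate $1$-forms on $TM$. Define $n$-forms on $TM$ by
\[
 \Psi_k=\sum_{|I|=2k}\operatorname{sgn}(I,I^c)\,\Pf(-\Omega_I)\wedge D\xi^{I^c}.
\]
They do not depend on the frame, and $\Psi_0$ is the vertical volume form. By Mathai--Quillen \cite{MQ}, the form $e^{-t|\xi|^2/2}\sum_k(-t)^{-k}\Psi_k$ is closed for every $t>0$. Comparing powers of $t$ gives
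\begin{equation}\label{eq:dPsi}
 dc\wedge\Psi_0=0,\qquad d\Psi_k=dc\wedge\Psi_{k+1},
 \qquad\text{where}\quad c=c(\xi)=\tfrac12(1-|\xi|^2).
\end{equation}

Let $P(e_I)$ be the value of $\Pf(-\Omega_I)$ on the vectors $e_i$, $i\in I$. It depends only on their span. For $|I|=2$ it is minus the sectional curvature. For $|I|=4$ it is the Gauss--Bonnet integrand of the restricted curvature tensor. By a theorem of Milnor \cite{Chern}, this number is nonnegative, and it is positive if the sectional curvature is negative. For every algebraic curvature tensor $R$, with $|R|^2=\sum R_{ijkl}^2$, we have the standard identities
\begin{equation}\label{eq:LK}
 2\sum_{|I|=2}P(e_I)=-\Scal,\qquad
 8\sum_{|I|=4}P(e_I)=|R|^2-4|\Ric|^2+\Scal^2.
\end{equation}

Call an $n$-plane in $T_xM\oplus T_xM$ \emph{nonnegative} if it has a basis $(p_ie_i,q_ie_i)$, where $(e_i)$ is an oriented orthonormal basis and $p_i,q_i\geq0$, $p_i+q_i=1$. We orient it by this basis. Graphs of positive definite operators are dense among such planes. Writing $p_I=\prod_{i\in I}p_i$, the value of $\Psi_k$ on the basis is
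\begin{equation}\label{eq:psi}
 \psi_k=\sum_{|I|=2k}P(e_I)\,p_I\,q_{I^c}.
\end{equation}
Thus $\psi_0,\psi_1,\psi_2\geq0$. For an operator $B\geq0$ with eigenbasis $(e_i)$ and eigenvalues $b_i$, put
\[
 E_k(B)=\sum_{|I|=2k}P(e_I)\,b_I.
\]
If $\psi_0>0$, then $\psi_k=\psi_0E_k(B)$ with $b_i=p_i/q_i$.

\subsection{Graphs of subdifferentials}
For a convex function $v$ on an open ball $U\subset M$, let
\[
 \partial v(x)=\{\xi: v\geq v(x)+\langle\xi,\log_x(\cdot)\rangle\},
 \qquad N_v=\{(x,\xi):\xi\in\partial v(x)\}\subset TU.
\]
In coordinates $v$ is semiconvex. We use the following standard facts \cite{AA,Fu}. The set $N_v$ is an oriented $n$-dimensional Lipschitz submanifold, with Minty's local charts $(x,\xi)\mapsto x+\tau\xi$ for small $\tau>0$. If uniformly semiconvex functions $v_j$ converge locally uniformly to $v$, then $N_{v_j}\to N_v$ as currents. Almost every tangent plane of $N_v$ is Lagrangian, and hence nonnegative by the monotonicity of $\partial v$.

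Let $\mu_k^v$ be the measure on $TU$ given by integrating $\Psi_k$ over $N_v$. It depends weakly continuously on $v$, and it is nonnegative for $k\leq2$. Integrating the horizontal volume form over $N_v$ gives the push-forward of the volume of $U$ by $\nabla v$.

\section{Estimates for the quadratic curvature term}\label{sec:algebra}

\begin{lemma}\label{lem:alg}
Let $n\leq6$. On a nonnegative plane with some $p_i=0$, we have $\psi_3=0$ and $\psi_1^2\geq2\psi_0\psi_2$.
\end{lemma}

\begin{proof}
The first claim is clear from \eqref{eq:psi}. For the second, we must show that $2E_2(B)\leq E_1(B)^2$ if $B$ has rank at most five. Pull back the curvature tensor by $B^{1/2}$. This gives a tensor $R$ of nonpositive sectional curvature on a space of dimension at most five, for which the two sums in \eqref{eq:LK} are $E_1(B)$ and $E_2(B)$.

Each Jacobi operator $J_z=R(\cdot,z)z$ is semidefinite, so $\tr J_z^2\leq(\tr J_z)^2$. Averaging over a standard Gaussian vector $z$ and using the Bianchi identity, we obtain
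\[
 |\Ric|^2+\tfrac32|R|^2\leq\Scal^2+2|\Ric|^2.
\]
Since $|\Ric|^2\geq\frac15\Scal^2$, it follows that
\[
 8E_2(B)\leq\tfrac53\Scal^2-\tfrac{10}3|\Ric|^2\leq\Scal^2=4E_1(B)^2.\qedhere
\]
\end{proof}

Suppose now that $n\geq4$ and that the sectional curvature is negative. For a positive definite form $A$ on $T_xM$, put
\[
 \gamma_x(A)=E_2(A^{-1})^{-1/4}.
\]
On the graph of $A$ we have $\psi_0=\gamma_x(A)^4\psi_2$.

\begin{lemma}\label{lem:gauge}
The function $\gamma_x$ is nondecreasing, concave and homogeneous of degree one. In coordinates, $\gamma_y(A)/\gamma_x(A)\to1$ as $y\to x$, uniformly in $A$. The function $A\mapsto\det A\cdot E_2(A^{-1})$ is nondecreasing and homogeneous of degree $n-4$.
\end{lemma}

\begin{proof}
The expression $P(\operatorname{span}(f_1,\dots,f_4))\,|f_1\wedge\dots\wedge f_4|^2$ is the restriction to decomposable vectors of a quadratic form $W_x$ on $\Lambda^4T_xM$. Taking its trace with respect to $A$, we get $E_2(A^{-1})=\sum_{|I|=4}W_x(f_I)$ for every $A$-orthonormal basis $(f_i)$. The form $W_x$ is continuous in $x$ and positive on nonzero decomposable vectors. This proves the claim about $\gamma_y/\gamma_x$.

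Given a symmetric form $A'$, choose $(f_i)$ to diagonalize it, with entries $a_i$. Then
\[
 E_2\bigl((A+tA')^{-1}\bigr)=\sum_{|I|=4}W_x(f_I)\prod_{i\in I}(1+ta_i)^{-1}.
\]
This is convex in $t$. So $\{\gamma_x\geq1\}$ is convex, and $\gamma_x$ is concave by homogeneity. If $A'\geq0$, the sum is nonincreasing in $t$, and its product with $\prod_{i=1}^n(1+ta_i)$ is nondecreasing.
\end{proof}

\section{The setting and the Gauss--Bonnet identity}\label{sec:setting}
We begin the proof of Proposition~\ref{prop:ABP}. As \eqref{eq:ABP} compares two measures on $(0,1)$, it suffices to treat $f\in C_c((0,1))$. Fix $o\in\Sigma$, and multiply the metric by $e^{2\delta d_o^2}$. Since $d_o^2$ is strictly convex, the new metric is complete and has negative sectional curvature. The boundary condition is restored by multiplying $u$ by a factor $1+O(\delta)$, and the left side of \eqref{eq:ABP} converges as $\delta\downarrow0$. \emph{We may thus assume that the sectional curvature is negative.}

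Choose $r_0$ with $\Sigma\subset B(o,r_0)$, and put $U=B(o,r_0+2)$ and
\[
 w_0=a\,(d_o^2+d_o-r_0^2-r_0)+\min u.
\]
Then $w_0\leq u$ on $\Sigma$. Fix $a\geq2$ so large that
\begin{equation}\label{eq:barrier}
 \gamma_x(\nabla^2w_0)\geq1\ \text{ on }U\setminus\{o\},\qquad
 w_0>\max u+2(r_0+2)\ \text{ on }\{d_o\geq r_0+1\}.
\end{equation}
Let $\Lambda>2$ be the Lipschitz constant of $w_0$ on $\overline U$. Let $\VV$ be the set of convex $\Lambda$-Lipschitz functions $v$ on $\overline U$ with $v\geq w_0$ on $\overline U$ and $v\leq u$ on $\Sigma$. It is a compact convex subset of $C(\overline U)$.

If $v\in\VV$, $d_o(x)\geq r_0+1$ and $\xi\in\partial v(x)$, then
\begin{equation}\label{eq:steep}
 \langle\xi,\nabla d_o\rangle\geq\frac{v(x)-v(o)}{d_o(x)}>2.
\end{equation}
Hence all the sets $N_v\cap\{|\xi|\leq2\}$ lie in one compact subset of $TU$, and there is $m_0>0$ with
\[
 \mu_2^v\{|\xi|\leq2\}\leq m_0\qquad\text{for all }v\in\VV.
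\]

Fix $0<\varepsilon<\frac18$. Choose a smooth function $\rho_0:\R\to[0,2/\varepsilon]$ with integral $1$ and support in $(0,\varepsilon)$, and put $\rho_{k+1}(s)=\int_0^s\rho_k$. Put $\chi(s)=\rho_1(s-2\varepsilon)$, so that $\chi\leq\rho_1$. We regard $\rho_k$ and $\chi$ as functions on $TM$ by evaluating them at $c(\xi)$.

\begin{lemma}\label{lem:GB}
Every $v\in\VV$ satisfies
\[
 \sum_{k=0}^3(-1)^k\int\rho_k\,d\mu_k^v=\int_{\R^n}\rho_0(c(\xi))\,d\xi=s_{n-1}+O(\varepsilon).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:dPsi}, the form $\Theta=\sum(-1)^k\rho_k\Psi_k$ is closed. It is supported in $\{|\xi|\leq1\}$. Consider smooth vector fields $V$ on $\overline B(o,r_0+1)$ with $\langle V,\nabla d_o\rangle>1$ on the boundary. They form a convex set, so by Stokes' theorem $\int V^*\Theta$ does not depend on $V$. Taking $V=t\nabla d_o^2$ and letting $t\to\infty$, we see that it equals the integral of $\Theta$ over a fiber. By \eqref{eq:steep}, this applies to the gradients of mollifications of $v$, whose graphs converge to $N_v$.
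\end{proof}

\section{Radial contractions of subdifferentials}\label{sec:contraction}
Fix $v\in\VV$. Let $\xi_0(x)$ be the shortest vector in $\partial v(x)$; this is a Borel vector field. For $0<t\leq1$, define
\[
 T_t:N_v\to N_v,\qquad T_t(x,\xi)=\bigl(x,\,t\xi+(1-t)\xi_0(x)\bigr).
\]

\begin{lemma}\label{lem:MCP}
We have $t^{n-4}(T_t)_\#\mu_2^v\leq\mu_2^v$.
\end{lemma}

\begin{proof}
By Lusin's theorem, it suffices to prove
\begin{equation}\label{eq:MCP}
 t^{n-4}\int_{\{x\in K\}}g\circ T_t\,d\mu_2^v\leq\int g\,d\mu_2^v
\end{equation}
for nonnegative $g\in C_c(TU)$ and compact sets $K\subset U$ on which $\xi_0$ is continuous. For $\delta>0$ and $y\in K$, put
\[
 \tilde v=v+2\delta d_o^2,\qquad
 \varphi_y=v(y)+\langle\xi_0(y),\log_y(\cdot)\rangle-\delta d_y^2+2\delta d_o^2.
\]
Then $\varphi_y\leq\tilde v-\delta d_y^2$, with equality at $y$, and $\nabla^2\varphi_y\geq2\delta$ at $y$. Choose $s\in(0,1)$ so small that, for all $y\in K$, the function $\varphi_y$ is convex on $B(y,2s)$ and $\nabla\varphi_y=\xi_0+O(\delta)$ on $K\cap B(y,2s)$. Next choose a finite set $Y\subset K$ with $\max_{y\in Y}\varphi_y>\tilde v-\delta s^2$ on $K$, and put
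\[
 w=\max\bigl\{\tilde v-\delta s^2,\ \max_{y\in Y}\varphi_y\bigr\},\qquad
 v_\delta=tv+(1-t)w.
\]
The function $\varphi_y$ can realize this maximum only where $d_y\leq s$. So $w$ and $v_\delta$ are convex. Moreover, $v_\delta\to v$ uniformly as $\delta\downarrow0$.

Partition $K$ into Borel sets $K_y\subset\{w=\varphi_y\}$, $y\in Y$. The diffeomorphism
\[
 F_y(x,\xi)=\bigl(x,\,t\xi+(1-t)\nabla\varphi_y(x)\bigr)
\]
sends the part of $N_v$ over $K_y$ into $N_{v_\delta}$. Its differential preserves horizontal components and sends the graph of $A$ to the graph of $tA+(1-t)\nabla^2\varphi_y\geq tA$. By Lemma~\ref{lem:gauge}, we have $F_y^*\Psi_2\geq t^{n-4}\Psi_2$ on graphs of positive definite forms over $K_y$. By density, the same holds on all nonnegative planes. Therefore
\[
 \int g\,d\mu_2^{v_\delta}\geq t^{n-4}\sum_{y\in Y}\int_{\{x\in K_y\}}g\circ F_y\,d\mu_2^v.
\]
Letting $\delta\downarrow0$ gives \eqref{eq:MCP}.
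\end{proof}

Write $Xg=\frac d{dt}\big|_{t=1}\,g\circ T_t$. Since $n\leq6$, the lemma gives $t^2\int g\circ T_t\,d\mu_2^v\leq\int g\,d\mu_2^v$ for $g\geq0$. Differentiation at $t=1$ yields the form in which we use it.

\begin{corollary}\label{cor:MCP}
Let $g\geq0$ be a bounded Borel function on $N_v$ vanishing for $|\xi|\geq2$. If $g\circ T_t$ is smooth in $t$ and $Xg$ is bounded, then
\[
 \int(2g+Xg)\,d\mu_2^v\geq0.
\]
\end{corollary}

\section{The choice of the weight}\label{sec:weight}
A \emph{weight} is a continuous function $\ell$ on $\{(x,\xi):x\in\overline U,\ |\xi|\leq\Lambda\}$ with values in $(0,1]$. For $v\in\VV$, let $\ell_v:N_v\to(0,1]$ be the function whose restriction to each set $\partial v(x)$ is the largest convex minorant of $\ell(x,\cdot)$ on that set. Put
\[
 J(\ell,v)=\int\bigl(\rho_0\ell^4-\sqrt2\,\chi\,\ell_v^2+c_+\bigr)\,d\mu_2^v.
\]
The first two terms are the price and the gain described in the introduction. The third bounds $\rho_2$.

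\begin{lemma}\label{lem:J}
The function $J(\ell,\cdot)$ is upper semicontinuous on $\VV$. If $\ell^2=\sum\theta_i\ell_i^2$ is a convex combination, then $J(\ell,v)\leq\sum\theta_iJ(\ell_i,v)$.
\end{lemma}

\begin{proof}
By Carath\'eodory's theorem, $\ell_v(x,\xi)$ is the minimum of $\sum_{j=0}^nt_j\ell(x,\xi_j)$ over all convex combinations $\xi=\sum t_j\xi_j$ with $\xi_j\in\partial v(x)$. Limits of subgradients are subgradients. Hence $(v,z)\mapsto\ell_v(z)$ is lower semicontinuous on the closed set $\{(v,z):z\in N_v\}\subset\VV\times TU$. This set carries the measures $\delta_v\otimes\mu_2^v$, which are weakly continuous in $v$. The first claim follows.

For the second, note that $\ell^4\leq\sum\theta_i\ell_i^4$. Also, $(\sum\theta_i(\ell_i)_v^2)^{1/2}$ is a convex minorant of $\ell$ on each $\partial v(x)$, so it is at most $\ell_v$.
\end{proof}

\begin{proposition}\label{prop:weight}
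For every $v\in\VV$ there is a weight $\ell$ with $J(\ell,v)<33\,m_0\varepsilon$.
\end{proposition}

\begin{proof}
All integrals are taken with respect to $\mu_2^v$. On $N_v$, put
\[
 L=1-\langle\xi,\xi_0\rangle,\qquad L_0=1-|\xi_0|^2,\qquad G=L^2-2cL_0.
\]
Since $\xi_0$ is the shortest vector of a convex set containing $\xi$, we have $|\xi_0|^2\leq\langle\xi,\xi_0\rangle\leq|\xi|^2$. Thus
\begin{equation}\label{eq:order}
 2c\leq L\leq L_0\leq1.
\end{equation}
Where $c\geq0$, we have $L\geq c+\frac12L_0$ and hence $0\leq G\leq L^2$. Direct differentiation gives
\[
 Xc=2c-L,\qquad XL=L-L_0,\qquad XG=2G.
\]

We first estimate the shell $Z=\{0<c<3\varepsilon\}$. Choose a smooth nondecreasing $\beta:\R\to[0,5\varepsilon]$ with $\beta=0$ on $(-\infty,-\varepsilon]$ and $\beta'=1$ on $[0,3\varepsilon]$. Corollary~\ref{cor:MCP}, applied to $\beta(c)$, gives $\int_Z(L-2c)\leq10\,m_0\varepsilon$. Therefore
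\begin{equation}\label{eq:shell}
 \int_ZL\leq16\,m_0\varepsilon.
\end{equation}

Where $L_0>0$, put
\[
 \ell_*=\frac{L_+}{8^{1/4}\sqrt{L_0}},\qquad g=\rho_1\frac{GL}{8L_0^2}.
\]
Where $L_0\leq0$, we have $c\leq0$, and we set $\ell_*=g=0$. By \eqref{eq:order}, both $g$ and $Xg$ are bounded, and
\[
 2g+Xg=-\rho_0\frac{(L-2c)GL}{8L_0^2}+\rho_1\frac{(5L-L_0)G}{8L_0^2}.
\]
On $\{c>0\}$, the inequalities \eqref{eq:order} also give
\[
 \frac{(5L-L_0)G}{8L_0^2}\leq\frac G{2L_0}=\sqrt2\,\ell_*^2-c
\]
and
\[
 \frac{(L-2c)GL}{8L_0^2}\geq\frac{L^4-2cL^3-2cL_0L^2}{8L_0^2}\geq\ell_*^4-\frac{cL}2.
\]
So Corollary~\ref{cor:MCP} yields $\int\rho_0(\ell_*^4-\frac12cL)\leq\int\rho_1(\sqrt2\,\ell_*^2-c)$, that is,
\[
 \int\bigl(\rho_0\ell_*^4-\sqrt2\,\chi\ell_*^2+c_+\bigr)
 \leq\int\Bigl(\frac{\rho_0cL}2+(\rho_1-\chi)\sqrt2\,\ell_*^2+(c_+-\rho_1c)\Bigr).
\]
The three terms on the right vanish outside $Z$. On $Z$ they are at most $L$, $L/2$ and $L/2$, respectively. By \eqref{eq:shell}, the left side is at most $32\,m_0\varepsilon$.

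It remains to replace $\ell_*$ by a weight. By Lusin's theorem, there is a continuous vector field $V$ on $\overline U$ such that $\mu_2^v\{|\xi|\leq2,\ V(x)\neq\xi_0(x)\}$ is as small as we wish. For $0<\eta<1$, put
\[
 \ell(x,\xi)=\max\Bigl\{\eta,\ \min\Bigl\{1,\
 \frac{1-\langle\xi,V\rangle}{8^{1/4}\sqrt{\max\{1-|V|^2,\eta\}}}\Bigr\}\Bigr\}.
\]
If $V(x)=\xi_0(x)$, then on $\partial v(x)$ the fraction is at most $1$ by \eqref{eq:order}. There $\ell$ is convex, so $\ell_v=\ell$, and $\ell\to\ell_*$ as $\eta\downarrow0$. The integrand of $J$ is bounded independently of the weight, so suitable $V$ and $\eta$ give the claim.
\end{proof}

\section{A fixed point}\label{sec:fixed}
For a weight $\ell$ and $v\in\VV$, let $\mathcal A(\ell,v)$ be the set of convex $\Lambda$-Lipschitz functions $w$ on $\overline U$ with $w\leq u$ on $\Sigma$ which satisfy, at almost every $x\in U$,
\begin{equation}\label{eq:adm}
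 c(\nabla w)\leq2\varepsilon,\qquad\nabla^2w>0,\qquad
 \gamma_x(\nabla^2w)\geq e^{w-v}\,\ell(x,\nabla w).
\end{equation}
Here $\nabla^2w$ is the Hessian in the sense of Alexandrov. By \eqref{eq:barrier}, this set contains $w_0$. It is closed under taking maxima, since the first and second derivatives of two convex functions agree almost everywhere on their coincidence set. Hence
\[
 \mathcal E(\ell,v)=\sup\mathcal A(\ell,v)
\]
belongs to $\VV$ and is a uniform limit of elements of $\mathcal A(\ell,v)$.

The factor $e^{w-v}$ makes $\mathcal E$ continuous. Indeed, suppose that
\[
 \|\log\ell-\log\ell'\|_\infty+\|v-v'\|_\infty\leq\delta.
\]
Then $w\in\mathcal A(\ell,v)$ implies $w-\delta\in\mathcal A(\ell',v')$, and likewise with the roles exchanged. So $\|\mathcal E(\ell,v)-\mathcal E(\ell',v')\|_\infty\leq\delta$.

\begin{proposition}\label{prop:fixed}
There are a weight $\ell$ and a function $v\in\VV$ with
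\[
 v=\mathcal E(\ell,v),\qquad J(\ell,v)<33\,m_0\varepsilon.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:J} and Proposition~\ref{prop:weight}, there are finitely many weights $\ell_i$ such that the open sets $\{J(\ell_i,\cdot)<33\,m_0\varepsilon\}$ cover $\VV$. Take a subordinate continuous partition of unity $(\theta_i)$ and put $\ell[v]=(\sum\theta_i(v)\ell_i^2)^{1/2}$. By Lemma~\ref{lem:J}, we have $J(\ell[v],v)<33\,m_0\varepsilon$ for every $v$. Schauder's theorem gives a fixed point of the continuous self-map $v\mapsto\mathcal E(\ell[v],v)$ of $\VV$.
\end{proof}

\section{The measures of the envelope}\label{sec:envelope}
Fix $\ell$ and $v$ as in Proposition~\ref{prop:fixed}, write $\mu_k=\mu_k^v$, and choose $w_j\in\mathcal A(\ell,v)$, $j\geq1$, converging uniformly to $v$.

\begin{lemma}\label{lem:sub}
We have $\mu_0\geq\ell_v^4\,\mu_2$.
\end{lemma}

\begin{proof}
Use global coordinates on $M$, and identify all cotangent spaces with $\R^n$. Let $\alpha$ be an affine function on $\R^n$, and let $x_0\in U$ be such that $\alpha<\ell(x_0,\cdot)$ on $\partial v(x_0)$. We claim that $\mu_0\geq\alpha_+^4\mu_2$ over a neighborhood of $x_0$. The lemma follows by letting $\alpha$ range over a countable dense set.

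For $x$ near $x_0$ and $j$ large, $dw_j(x)$ is close to $\partial v(x_0)$. By \eqref{eq:adm} and Lemma~\ref{lem:gauge}, there are thus $\delta>0$ and a neighborhood $O$ of $x_0$ such that
\[
 \gamma_y\bigl(\nabla^2w_j(x)\bigr)\geq\alpha(dw_j(x))+\delta
\]
for all large $j$, almost all $x\in O$ and all $y\in O$.

Let $\kappa_\sigma$ be a mollifier at scale $\sigma$. The singular part of the distributional Hessian of $w_j$ is nonnegative, the Christoffel symbols are smooth, and $|\nabla w_j|\leq\Lambda$. Hence, for a constant $C$ independent of $j$ and $\sigma$, the smooth function $\tilde w_j=w_j*\kappa_\sigma+C\sigma d_o^2$ satisfies
\[
 \nabla^2\tilde w_j\geq(\nabla^2w_j)*\kappa_\sigma.
\]
Now $\gamma_y$ is concave and nondecreasing, and $\alpha$ is affine. For small $\sigma$, Jensen's inequality therefore gives $\gamma_y(\nabla^2\tilde w_j(y))\geq\alpha(d\tilde w_j(y))$ on a fixed smaller neighborhood of $x_0$. Over this neighborhood, $\mu_0^{\tilde w_j}\geq\alpha_+^4\mu_2^{\tilde w_j}$. Let $j\to\infty$ and $\sigma\to0$.
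\end{proof}

\begin{corollary}\label{cor:gain}
We have $\int\rho_1\,d\mu_1\geq\sqrt2\int\chi\ell_v^2\,d\mu_2$ and $|\int\rho_3\,d\mu_3|\leq C\varepsilon^2$, where $C$ does not depend on $\varepsilon$.
\end{corollary}

\begin{proof}
By the first condition in \eqref{eq:adm}, the horizontal volume form vanishes almost everywhere on $N_{w_j}\cap\{c>2\varepsilon\}$. This property passes to $N_v$. So Lemma~\ref{lem:alg} applies to almost every tangent plane of $N_v\cap\{c>2\varepsilon\}$. Together with Lemma~\ref{lem:sub}, it gives $\psi_1\geq\sqrt2\,\ell_v^2\psi_2$ there. Since $\chi\leq\rho_1$ and $\chi$ vanishes for $c\leq2\varepsilon$, the first claim follows.

Moreover, $\mu_3$ is concentrated on $\{c\leq2\varepsilon\}$, where $\rho_3\leq2\varepsilon^2$. For $n\leq5$ it vanishes. For $n=6$ its total variation is $\int_U|P(T_xM)|\,dx$.
\end{proof}

Let $\mathcal C$ be the part of $N_v$ lying over the compact set $\{x\in\Sigma:v(x)=u(x)\}$.

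\begin{lemma}\label{lem:super}
We have $\mu_0\leq\ell^4\mu_2$ on $\{0<c<\varepsilon\}\setminus\mathcal C$.
\end{lemma}

\begin{proof}
Otherwise this set contains a point $(x,\xi)$ at which $N_v$ has a nonnegative tangent plane with $\psi_0>\ell^4\psi_2$. The plane has the form $\{(B\zeta,\zeta):\zeta\in T_xM\}$, where $B\geq0$ and $E_2(B)<\ell(x,\xi)^{-4}$. Choose $\delta>0$ so small that $A=(B+\delta)^{-1}$ satisfies $\gamma_x(A)>\ell(x,\xi)$. In normal coordinates at $x$, put
\[
 \varphi(y)=v(x)+\langle\xi,y\rangle+\tfrac12\langle Ay,y\rangle,\qquad F=v-\varphi.
\]

We claim that $F$ has a strict local minimum at $0$. The graph of $\partial F$ is tangent at $(0,0)$ to the plane $\{(B'\zeta,\zeta)\}$, where $B'=B(B+\delta)/\delta\geq0$. For small $\tau>0$, consider the local Moreau envelope
\[
 F_\tau(z)=\min_y\Bigl(F(y)+\frac{|y-z|^2}{2\tau}\Bigr).
\]
It is $C^{1,1}$ near $0$, with $F_\tau(0)=0$, and its gradient $\zeta$ at $z$ is characterized by $\zeta\in\partial F(z-\tau\zeta)$. Hence $\nabla F_\tau(z)=(B'+\tau)^{-1}z+o(|z|)$. Since $F\geq F_\tau$, the claim follows.

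On a small closed ball $O\subset U$ around $x$, the function $\varphi$ satisfies all the inequalities \eqref{eq:adm} strictly, and $|\nabla\varphi|<\Lambda$. We may also assume that $\varphi<v$ on $\partial O$ and, since $(x,\xi)\notin\mathcal C$, that $\varphi<u$ on $\Sigma\cap O$. All these properties persist for $\varphi+\eta$ with $\eta>0$ small. For large $j$, replacing $w_j$ on $O$ by $\max\{w_j,\varphi+\eta\}$ thus gives an element of $\mathcal A(\ell,v)$. Its value at $x$ exceeds $v(x)$, which contradicts $v=\mathcal E(\ell,v)$.
\end{proof}

\section{Completion of the proofs}\label{sec:end}

\begin{proof}[Proof of Proposition~\ref{prop:ABP}]
Insert Corollary~\ref{cor:gain}, Lemma~\ref{lem:super} and the bound $\rho_2\leq c_+$ into Lemma~\ref{lem:GB}. We get
\[
 s_{n-1}\leq\int_{\mathcal C}\rho_0\,d\mu_0+J(\ell,v)+O(\varepsilon).
\]
Since $m_0$ does not depend on $\varepsilon$, Proposition~\ref{prop:fixed} yields
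\begin{equation}\label{eq:contact}
 \int_{\mathcal C}\rho_0\,d\mu_0\geq s_{n-1}-O(\varepsilon).
\end{equation}

Let $(x,\xi)\in\mathcal C$ with $|\xi|<1$. The function $u-\langle\xi,\log_x(\cdot)\rangle$ on $\Sigma$ attains its minimum at $x$. The boundary condition forces $x\notin\partial\Sigma$. Hence $\xi=\nabla u(x)+y$ with $y\in\nu_x\Sigma$. If $\Sigma$ and $u$ are twice differentiable at $x$, then also $\nabla^2u-\langle\II,y\rangle\geq0$.

The pull-back of $\Psi_0$ under the locally Lipschitz map $\nu\Sigma\to TM$, $(x,y)\mapsto(x,\nabla u+y)$, has density $\pm\det(\nabla^2u-\langle\II,y\rangle)$. Let $\lambda$ be the measure on $[0,1)$ for which the left side of \eqref{eq:ABP} equals $\int f\,d\lambda$. The area formula and \eqref{eq:contact} give
\[
 \liminf_{\varepsilon\downarrow0}\int\rho_0\Bigl(\frac{1-s^2}2\Bigr)\,d\lambda(s)\geq s_{n-1}.
\]
For $0<r<1$, the function $u/r$ satisfies our hypotheses as well. Applying the last inequality to it, we obtain
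\[
 \liminf_{\varepsilon\downarrow0}\int\frac1r\,\rho_0\Bigl(\frac{1-s^2/r^2}2\Bigr)\,d\lambda(s)\geq s_{n-1}r^{n-1}.
\]
For nonnegative $f\in C_c((0,1))$, the functions $s\mapsto\int f(r)r^{-1}\rho_0(\frac12(1-s^2/r^2))\,dr$ converge uniformly to $f$. Fatou's lemma now gives $\int f\,d\lambda\geq s_{n-1}\int f(r)r^{n-1}\,dr$, which is \eqref{eq:ABP}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $4\leq n\leq6$, take $u=0$ in \eqref{eq:ABP} and use polar coordinates in $\nu_x\Sigma$. This gives \eqref{eq:CL}. By homogeneity, \eqref{eq:CL} is equivalent to
\[
 \int_{\nu\Sigma}e^{-|y|^2/2}\detp\langle\II,y\rangle\geq(2\pi)^{n/2}.
\]
Both sides gain the factor $\sqrt{2\pi}$ if $M$ is replaced by $M\times\R$, so the case $n\leq3$ follows as well. For a convex hypersurface, the integrand in \eqref{eq:CL} equals $GK$ at the inner normal and $0$ at the outer one. This gives \eqref{eq:main}.
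\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MS}]
We follow \cite{Brendle}. If $n\leq3$, replace $M$ by $M\times\R^{4-n}$; the codimension $k$ of $\Sigma$ remains at most two. By subadditivity of $t^{(m-1)/m}$, we may assume that $\Sigma$ is connected. The left side of \eqref{eq:MS} is positive, since $M$ contains no closed minimal submanifold. Scale $h$ so that it equals $m\int_\Sigma h^{m/(m-1)}$. We must show that $\int_\Sigma h^{m/(m-1)}\geq\omega_m$.

By this normalization, the equation
\[
 \operatorname{div}(h\nabla u)=mh^{\frac m{m-1}}-\sqrt{|\nabla h|^2+h^2|H|^2}
\]
has a solution $u\in C^2(\Sigma)$ with outer conormal derivative $1$. If $|\nabla u+y|<1$, the Cauchy--Schwarz inequality gives $\Delta u-\langle H,y\rangle\leq mh^{1/(m-1)}$. By the arithmetic-geometric mean inequality,
\[
 \detp\bigl(\nabla^2u-\langle\II,y\rangle\bigr)\leq h^{\frac m{m-1}}.
\]
Let $b<k/2$, so that $b<1$, and take $f(s)=(1-s^2)^{-b}$ on $[0,1)$. There is a finite constant $C_b>0$ such that
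\[
 \int_{\R^k}f(|(p,y)|)\,dy=C_b\,(1-|p|^2)_+^{k/2-b}\leq C_b\qquad(p\in\R^m).
\]
Thus \eqref{eq:ABP}, divided by $C_b$, gives
\[
 \int_\Sigma h^{\frac m{m-1}}\geq\int_{\R^m}(1-|p|^2)_+^{k/2-b}\,dp.
\]
The right side tends to $\omega_m$ as $b\uparrow k/2$.
\end{proof}

\end{document}
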